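\documentclass{amsbook}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}
\frontmatter
\title[Dilations and Unconditional Bases]{Dilations, Framings, and a Non-Hilbertian Space All of Whose Subspaces Have Unconditional Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B15, 46B03; Secondary 42C15, 46B07, 46C15, 47A20}
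\keywords{unconditional bases, framings, dilations, characterizations of Hilbert space}

\begin{abstract}
Every closed subspace of a separable Hilbert space has an unconditional basis. It has long been asked whether this property characterizes Hilbert space up to isomorphism. We show that it does not. There is a reflexive Banach space, not isomorphic to a Hilbert space, in which every infinite-dimensional closed subspace has an unconditional basis with a uniform constant. The proof is a dilation argument. Each subspace is first dilated to a space with an unconditional basis, in such a way that the complement also has one. The complement is then made small enough to be cancelled.
\end{abstract}

\maketitle
\tableofcontents
\mainmatter

\chapter*{Introduction}

A \emph{framing} of a Banach space $Y$ is a sequence $(y_i,y_i^*)$ such that $y=\sum y_i^*(y)y_i$ unconditionally for every $y\in Y$. Casazza, Han and Larson \cite{CHL} showed that framings are exactly the compressions of unconditional bases to complemented subspaces. Han, Larson, Liu and Liu \cite{HLLL} developed this into a dilation theory for operator-valued measures, a central concern of which is to decide when Banach space dilations produce something that Hilbert space theory does not. For framings of a Hilbert space they produce nothing new: Tselishchev \cite{T} proved that these can always be rescaled to dual frames, correcting \cite[Theorem 5.1]{HLLL}.

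We consider the opposite comparison. In a Hilbert space, a frame can be compressed to any closed subspace, and that subspace has a basis of its own. Is Hilbert space the only Banach space all of whose closed subspaces have unconditional bases? This is a classical problem. It is recorded in \cite[Section 4]{KT1}, and \cite{ACK} describes it as a major open question of the field. Our main result answers it in the negative.

\bigskip
\noindent{\bf Theorem A.} {\it Over the real or the complex field, there are a reflexive Banach space $X$, not isomorphic to a Hilbert space, and a constant $K$ such that every infinite-dimensional closed subspace of $X$ has a $K$-unconditional basis.}
\bigskip

In particular every closed subspace of $X$ has a framing and has local unconditional structure.

Much of the earlier work pointed toward a positive answer. Komorowski and Tomczak-Jaegermann proved that a space with this property is $\ell_2$-saturated \cite{KT1}, a theorem which is one half of the solution of the homogeneous space problem \cite{G}. They also proved that if $\ell_2(X)$ has the property, then $X$ is Hilbertian \cite{KT2}. In the other direction, Johnson \cite{J} constructed a non-Hilbertian space all of whose subspaces have Schauder bases. Johnson and Szankowski \cite{JS} found a non-Hilbertian space with a symmetric basis all of whose subspaces have the approximation property. Closest to our result, Casazza and Kalton \cite{CK} found a non-Hilbertian Orlicz sequence space in which a subspace has an unconditional basis provided that it has an unconditional decomposition into spaces of bounded dimension.

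Like those examples, ours departs from Hilbert space very slowly. It is an $\ell_2$-sum of finite-dimensional spaces, normed essentially by
\[
\|x\|^2=|x|^2+\sum_{k<L}2^k\,\operatorname{dist}\bigl(x,\{\text{vectors with at most $n_k$ nonzero entries}\}\bigr)^2 ,
\]
where $|x|$ and the distances are Euclidean and $(n_k)$ grows very fast. The substance of the paper is an estimate that does not depend on $L$.

\bigskip
\noindent{\bf Theorem B.} {\it There is an absolute constant $K$, and there are finite-dimensional spaces $E$ with $1$-symmetric bases and arbitrarily large distance from Euclidean space, such that $Y\oplus\ell_2$ has a $K$-unconditional basis for every subspace $Y\subset E$.}
\bigskip

The proof takes place in a class of \emph{model spaces}, obtained from the above norm by giving weights to the coordinates. Its first part is a dilation theorem in which the size of the dilation space is controlled by the subspace itself (Theorem \ref{th:summary}).

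\bigskip
\noindent{\bf Theorem C.} {\it Let $Y$ be a subspace of a model space. There are model spaces $Q,D,M$ and a Hilbertian model space $H$ such that $Y\oplus Q$ is isomorphic to $D$, the space $M$ is complemented in $Y\oplus H$, and $D$ is complemented in the sum of $A$ copies of $M$. The integer $A$ and all the constants are absolute.}
\bigskip

The second part removes $Q$. We split model spaces off $Y$ a bounded number of times. Together they are large enough to supply the space $Q$ needed by the remainder.

Several standard ideas are used in the proofs, which are otherwise self-contained. They are the Halmos dilation of a contraction, the Riccati method for Hardy inequalities, the truncation behind Kaplansky's density theorem, Erd\H os's deletion of short cycles, the selection of columns of maximal volume, and Pe\l czy\'nski's decomposition method. The splitting along a forest in Chapter 2 is modelled on Haagerup's inequality for free groups. The passage from Theorem B to Theorem A follows the method of \cite{J}.

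The paper is organized as follows. Chapter 1 introduces the model spaces and sparse approximations of matrices. Chapter 2 shows how to reduce the dimension of a dilation space. Chapter 3 constructs the dilations and proves Theorem C. Chapter 4 proves Theorem B, and Chapter 5 proves Theorem A.

\chapter{Preliminaries}

\section{Model Spaces}

The scalar field $\K$ is $\mathbb R$ or $\mathbb C$. Until Chapter 5 we fix an integer $L$ and integers $n_0<n_1<\dots<n_L$, and we put $n_k=\infty$ for $k>L$.

A number is \emph{$k$-bounded} if it is at most a function of $L$ and $n_k$ which does not depend on the spaces or operators being considered. Only finitely many such functions occur for each $k$. We assume that $n_0$ is sufficiently large in terms of $L$, and that $n_{k+1}$ exceeds all the $k$-bounded numbers that occur. Constants implicit in $\lesssim$, $\approx$ and $O(\cdot)$ are absolute, as are $C$ and $r$, which may change from line to line. \emph{In particular they do not depend on $L$.}

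We write $|x|$ for the Euclidean norm, $|T|$ for the corresponding operator norm, $|T|_2$ for the Hilbert--Schmidt norm, and $\chi_S$ for a coordinate projection.

A \emph{model space} is a finite-dimensional coordinate space in which each coordinate $i$ has a \emph{class} $\cl(i)\in\{0,\dots,L\}$. Its \emph{sizes} are the numbers of coordinates in the various classes. Let $\Sigma_k$ be the set of vectors supported on at most $n_k$ coordinates, all of class at most $k$. Let $d_k(x)$ be the Euclidean distance from $x$ to $\Sigma_k$. It is attained at a restriction of $x$, which we call a \emph{best approximant}. Put
\[
\|x\|^2=|x|^2+\sum_{k=0}^{L-1}2^kd_k(x)^2 .
\]
Then
\begin{equation}\label{eq:basic}
\sum_i2^{\cl(i)}|x_i|^2\le\|x\|^2\le2^L|x|^2,\qquad \|e_i\|^2=2^{\cl(i)} .
\end{equation}
Euclidean errors of relative size $2^{O(L)}/n_0$ are therefore harmless. We call them \emph{tiny}.

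This quasi-norm is uniformly equivalent to a norm for which the coordinates are $1$-unconditional. To see this, replace $d_k(x)$ by
\[
K_k(x)=\inf\{|u|+n_k^{-1/2}\|v\|_{\ell_1}: x=u+v,\ v\text{ supported in classes}\le k\},
\]
and note that $d_k\le K_k$ and $K_{k+1}(x)\le d_k(x)+(n_k/n_{k+1})^{1/2}|x|$. We use this norm whenever the triangle inequality is needed.

A \emph{space} means a subspace of a model space, and direct sums are formed by taking disjoint unions of coordinates. For an operator between spaces, $\|T\|$ is the larger of its operator norms for $\|\cdot\|$ and for $|\cdot|$. We call $T$ a \emph{morphism} if $\|T\|\lesssim1$. Isomorphisms, denoted $\cong$, factorizations and projections are always implemented by morphisms.

\begin{lemma}\label{le:basic}
\begin{enumerate}
\item[(i)] If $x_k\in\Sigma_{k+r}$ for $k<L$, and $x_L=x$, then
\[
\|x\|^2\lesssim|x_0|^2+\sum_{k=1}^L2^k|x_k-x_{k-1}|^2 .
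\]
The reverse inequality holds for best approximants $x_k\in\Sigma_k$.
\item[(ii)] If $x$ is split into at most $n_0$ disjointly supported pieces $x^s$, then $\|x\|^2\approx\sum\|x^s\|^2$.
\item[(iii)] Suppose that $|T|\lesssim1$, that $T$ raises classes by at most $r$, and that its columns of class $j$ have at most $n_{j+r}$ nonzero entries. Then $T$ is a morphism. In particular, changing classes by at most $r$ gives an isomorphic model space.
\item[(iv)] Every model space is isomorphic to a subspace of one in which all classes are $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use $d_{k+r}(x)\le\sum_{j>k}|x_j-x_{j-1}|$ and Hardy's inequality for geometric weights. For (ii), use $d_{k+1}(x)^2\le\sum d_k(x^s)^2\le d_k(x)^2$. In (iii), $T\Sigma_k\subset\Sigma_{k+r+1}$. For (iv), send the $e_i$ to normalized indicators of disjoint sets of cardinalities $n_{\cl(i)}$. The image $x'$ of $x$ satisfies $d_{k+1}(x')\le d_k(x)$ and $d_k(x)^2\le d_k(x')^2+(n_k/n_{k+1})|x|^2$.
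\end{proof}

\section{Thin Spaces}

A model space is \emph{thin} if it has at most $n_{k+C}$ coordinates of each class $k$. There is thus no restriction on the last $C$ classes. On a thin space $\|x\|^2\approx\sum2^{\cl(i)}|x_i|^2$, so a thin space is uniformly Hilbertian. An operator is \emph{thin} if it factors through a thin space.

\begin{lemma}\label{le:thin}
Let $R:E\to E'$ be an operator between model spaces with $|R|\lesssim1$. Each of the following conditions implies that $R$ is thin.
\begin{enumerate}
\item[(i)] There are sets $S_k$ of at most $n_{k+C}$ coordinates of class at most $k$ such that $\sum_{k<L}2^k|(1-\chi_{S_k})Rx|^2\lesssim\|x\|^2$.
\item[(ii)] $R$ is a morphism, and $E$ is the sum of coordinate subspaces $E_g$, $0\le g<L$, with $\dim E_g\le n_{g+C}$ and $2^g|Ru|^2\lesssim\|u\|^2$ for $u\in E_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Give each coordinate $i$ of $E'$ the new class $\min\{k:i\in S_k\}$, or $L$ if there is no such $k$. The resulting space is thin, and $R$ factors through it.

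(ii) Let $F_k=\sum_{g\le k}RE_g$. Let $S_k$ consist of the coordinates of class at most $k$ at which the orthogonal projection onto $F_k$ has diagonal entry at least $4^{-L}/n_k$. For $y\in F_k$ we have $|(1-\chi_{S_k})y|^2\le d_k(y)^2+4^{-L}|y|^2$. Hence for $u=\sum u_g$,
\[
|(1-\chi_{S_k})Ru|\lesssim d_k(Ru)+\sum_{g>k}|Ru_g|+2^{-L}|u| .
\]
Hardy's inequality now gives (i).
\end{proof}

\begin{lemma}\label{le:lift}
Let $T:Y\to Y'$ and $S:Y'\to Y$ be morphisms. Suppose that $1-ST$ and $1-TS$ factor through a model space $N$ with sizes $\nu_k$. Then $Y\oplus N'\cong Y'\oplus N''$, where $N'$ and $N''$ are model spaces with at most $CL\sum_{j\le k}\nu_j$ coordinates of each class $k<L$.
\end{lemma}

\begin{proof}
Write $1-ST=ab$ through $N$. The map $(T,b):Y\to Y'\oplus N$ has the left inverse $(S,a)$. Thus $Y\oplus V\cong Y'\oplus N$, where $V$ is the range of an idempotent with entries $1-TS$, $-Ta$, $-bS$, $1-ba$. This idempotent factors through $N_0=N\oplus N\oplus N$, so $N_0\cong V\oplus V'$ for some $V'$.

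Let a superscript $(j)$ indicate that all classes below $j$ have been raised to $j$. The new squared norm is equivalent to $\|x\|^2+2^j|x|^2$, so morphisms remain morphisms. Regarding $V$ and $V'$ as subspaces of $N_0$, we get
\[
V\oplus\bigoplus_{j=1}^LN_0^{(j)}\cong\bigoplus_{j=1}^L\bigl(V^{(j-1)}\oplus V'^{(j)}\bigr)\oplus V^{(L)}\cong\bigoplus_{j=1}^LN_0^{(j)}\oplus V^{(L)} .
\]
The space $V^{(L)}$ is a model space of class $L$. Add $\bigoplus_jN_0^{(j)}$ to both sides of $Y\oplus V\cong Y'\oplus N$.
\end{proof}

\section{Sparse Approximations}

A matrix is \emph{$s$-sparse} if each row and column has at most $s$ nonzero entries. An operator with $|T|\lesssim1$ is \emph{$k$-local} if, for every $\xi>0$, it is within $\xi$ of an $s$-sparse matrix, with $s$ bounded in terms of $\xi$, $L$ and $n_k$. (For $k=-1$ omit $n_k$.) Locality is preserved by sums, products and continuous functions of Hermitian operators. Lemma \ref{le:basic}(iii) applies to $k$-local operators between classes $k+O(1)$, since they are sparse up to a tiny error.

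Let $W$ be a Hermitian contraction. Given parameters $\sigma_t,R_t>0$, put $\tau_t=\sigma_te^{-R_t}$, assume $\sigma_{t+1}\le\tau_t$, and define
\[
(W_t)_{ij}=\psi_t(|W_{ij}|)W_{ij},\qquad \psi_t(s)=\min\bigl\{1,\max\{0,1+R_t^{-1}\log(s/\sigma_t)\}\bigr\}.
\]
Then $W_t$ is $\tau_t^{-2}$-sparse and $|W_t|\le1/\tau_t$.

\begin{lemma}\label{le:sparse}
Given $n$, $\xi>0$ and finitely many bounded continuous functions $\varphi$ on $\mathbb R$, there is an integer $T$ such that the following holds whenever $1/\sigma_t$ and $R_t$ increase fast enough, independently of $W$. Let $t$ be uniformly distributed on any $T$ consecutive indices, and let $\Lambda$ be a set of at most $n$ coordinates. Then there are coordinate projections $\Pi_t\ge\chi_\Lambda$ such that
\[
\E\,|\varphi(W_t)w-\varphi(\Pi_tW\Pi_t)w|\le\xi|w|\qquad(\operatorname{supp}w\subset\Lambda).
\]
\end{lemma}

\begin{proof}
Begin with $\Lambda_t=\Lambda$ at the first index. Put $M_i=\max_{j\in\Lambda_t}|W_{ij}|$ and $\Lambda_{t+1}=\Lambda_t\cup\{i:M_i>\tau_t\}$, and let $\Pi_t=\chi_{\Lambda_t}$. The cardinality $\#\Lambda_t$ is bounded in terms of $n$ and the earlier parameters.

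On $\Lambda_t\times\Lambda_t$, the matrices $W_t$ and $W$ differ in norm by at most $\sigma_t\#\Lambda_t$. For $j\in\Lambda_t$ we also have
\[
|\psi_t(|W_{ij}|)-\psi_t(M_i)|\,|W_{ij}|\le M_i/R_t,\qquad\sum_iM_i^2\le\#\Lambda_t .
\]
Thus $(1-\Pi_t)W_t\Pi_t$ is within $\#\Lambda_t/R_t$ of a diagonal contraction times $(\Pi_{t+1}-\Pi_t)W\Pi_t$. So, with an error as small as we wish,
\begin{equation}\label{eq:gap}
|(W_t-\Pi_tW\Pi_t)v|\le|(\Pi_{t+1}-\Pi_t)Wv|+\text{error}\cdot|v|\qquad(v=\Pi_tv).
\end{equation}

Suppose that $|x_t|\le1$ and $\E|x_{t+1}-x_t|\le\zeta$. Divide the indices into blocks of length $l$ and replace $x_t$ by its first value in each block. The projections $\Pi_{t+1}-\Pi_t$ are orthogonal, so
\[
\E|(\Pi_{t+1}-\Pi_t)Wx_t|\lesssim l^{-1/2}+l\zeta+l/T .
\]
Apply this inductively to $x_t=(\Pi_tW)^mw$ with $|w|=1$. For each $m$, both $\E|x_{t+1}-x_t|$ and $\E|(\Pi_{t+1}-\Pi_t)Wx_t|$ tend to $0$ as $T\to\infty$, uniformly in $W$ and $w$.

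By \eqref{eq:gap}, the power series of $e^{is\Pi_tW\Pi_t}w$ and Duhamel's formula, the conclusion holds for $\varphi(x)=e^{isx}$, uniformly for bounded $s$. It follows for $\varphi\in C_0(\mathbb R)$. Finally, if $\varphi_0\in C_c(\mathbb R)$ equals $1$ on $[-1,1]$, then $\varphi_0(W_t)w$ is close to $w$ on average. A bounded $\varphi$ may therefore be replaced by $\varphi\varphi_0$.
\end{proof}

\begin{corollary}\label{co:sparse}
Let $a$ be a rectangular matrix with $|a|\lesssim1$, and let $n$ be given. There is an $s$-sparse matrix $a'$, with $|a'|\lesssim1$ and $s$ depending only on $n$, with the following property. If $u$ has at most $n$ nonzero entries and $\Lambda$ has at most $n$ elements, then
\[
|a'u-\Delta au|\le n^{-10}|u|
\]
for some diagonal $0\le\Delta\le1$ which equals $1$ on $\Lambda$. The same holds for $a'^*$ and $a^*$.
\end{corollary}

\begin{proof}
Apply the lemma to the normalized Hermitian dilation $W$ of $a$, with $\varphi$ the nearest point map onto $[-1,1]$. Take the corner of $\E\varphi(W_t)$, replace $\varphi$ by a polynomial approximation, and let $\Delta=\E\Pi_t$.
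\end{proof}

\chapter{Compression of Dilation Spaces}

The dilation spaces of Chapter 3 have too many coordinates, most of which contribute very little. Here we show that coordinates can be merged until their number is comparable to their total contribution.

\begin{theorem}\label{th:compress}
Let $a:Z\to E'$ and $b:E\to Z$ be morphisms between model spaces. Suppose that the coordinates of $Z$ have weights $t_i$ satisfying
\[
2^{-\cl(i)}\|ae_i\|^2+|ae_i|^2+|b^*e_i|^2\le t_i,\qquad 1/n_{\cl(i)+r}\le t_i\lesssim1 .
\]
Put $m_j=\sum_{\cl(i)=j}t_i$.
\begin{enumerate}
\item[(i)] For each fixed $\eta>0$, the operator $ab$ is within $\eta$ of an operator that factors through a model space with sizes at most $Cm_j+n_{j+C}$. The constants depend on $\eta$.
\item[(ii)] Suppose that $E=E'$, that $p$ is a morphism with $pa=a$, and that $(ba)_{ii}\gtrsim t_i$ for all $i$. Then there are a model space $D$ with sizes at least $m_j/C-n_{j+C}$, and morphisms $a':D\to E$ and $b':E\to D$, such that $1-b'pa'$ is thin.
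\end{enumerate}
\end{theorem}

The proof occupies this chapter. We shall \emph{discard} some coordinates of $Z$. In (i) this means that they are included, unchanged, in the space through which we factor. In (ii) they are simply omitted.

\section{Reduction to Sparse Matrices}

\step{Equal weights.} Take $r\ge1$, discard the classes $j>L-r$, and put $\tau_j=n_{j+r}^{-2}$. Replace a coordinate $i$ of class $j$ by $\lceil t_i/\tau_j\rceil$ copies, and embed $e_i$ as their normalized sum. This isometry and its adjoint are morphisms. We may therefore assume that class $j$ has $N_j\approx m_j/\tau_j$ coordinates, each of weight between $\tau_j/2$ and $\tau_j$. Discard the classes with $N_j\le n_{j+C_0}$, where $C_0$ is a large absolute constant. They form a thin space.

\step{Groups.} Let $\Xi$ be a function growing sufficiently fast in terms of $L$. There are at most $L+1$ numbers $N_j$. So for each $g<L$ we can choose a $g$-bounded $\nu_g\ge n_g$ such that no $N_j$ lies in $(\nu_g,\Xi(\nu_g)]$. Put $\nu_L=\infty$, and let $Z_g$ be the sum of the remaining classes with $\nu_g<N_j\le\nu_{g+1}$. Then $\dim Z_g\le n_{g+3}$, and each class $j$ in $Z_g$ satisfies
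\[
j+C_0\le g+1,\qquad N_j>\Xi(\nu_g).
\]
From each such class we shall discard a number of coordinates bounded in terms of $\nu_g$ and $L$. By the choice of $\Xi$, this number is much smaller than $m_j$.

\step{Sparse approximants.} Let $\chi_g$ be the projection onto $Z_g$. Apply Corollary \ref{co:sparse}, with $n=n_g$, to $a\chi_g$ and to $\chi_gb$, after restricting $E$ and $E'$ to the classes at most $g$. Call the results $a_g$ and $b_g$. Their sparsity is $g$-bounded, and they satisfy the weight inequalities up to a constant. Split the argument into its best approximant in $\Sigma_g$ and the rest, and take for $\Lambda$ the support of a best approximant of the image. This gives
\begin{equation}\label{eq:heavy}
\begin{aligned}
2^g|(a-a_g)u|^2&\lesssim\|u\|^2\qquad(u\in Z_g),\\
|(\chi_gb-b_g)x|^2&\lesssim d_g(x)^2+d_g(bx)^2+|x|^2/n_g .
\end{aligned}
\end{equation}
The same splitting shows that $a_g$ and $b_g$ are morphisms. Indeed, on $\Sigma_g$ they are dominated coordinatewise by $a$ and $b$, up to a tiny error. Their ranges involve at most $n_{g+4}$ coordinates of class at most $g$, so that $\|y\|^2\lesssim2^g|y|^2$ on these ranges.

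The \emph{support} of a coordinate $i$ of $Z_g$ is the union of the supports of $a_ge_i$ and $b_g^*e_i$. Discard each coordinate of $Z_g$ whose support meets that of a coordinate in a lower group. Their number is bounded in terms of $\nu_g$ and $L$. Now $a^\circ=\bigoplus a_g$ and $b^\circ=\bigoplus b_g$ are morphisms, by Lemma \ref{le:basic}(ii). On the retained coordinates, $a-a^\circ$ and $b-b^\circ$ are thin, by \eqref{eq:heavy} and Lemma \ref{le:thin}. From now on we can work in one group at a time.

\section{Merging Coordinates}

Fix $g$. Call two coordinates of $Z_g$ \emph{neighbours} if their supports meet. In case (ii), also call $i$ and $i'$ neighbours if
\[
|\ip{(1-p)a_ge_i}{(1-p)a_ge_{i'}}|\ge n_g^{-10}.
\]
Each coordinate has a $g$-bounded number of neighbours.

Let $\mu$ be an absolute constant, small in case (i) and large in case (ii). Partition each class $j$ of $Z_g$ at random into \emph{buckets} of $\lceil\mu/\tau_j\rceil\le n_g$ coordinates, discarding the remainder. Let $l$ be a $g$-bounded integer, to be specified in the next section. Two coordinates are \emph{close} if they are joined by a chain of at most $ln_g$ neighbours. A \emph{cycle} consists of distinct buckets $B_1,\dots,B_m$, with $1\le m\le l$, and distinct coordinates $i_s,i_s'\in B_s$, such that $i_s'$ is close to $i_{s+1}$ for all $s$ modulo $m$.

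The expected number of cycles is $g$-bounded. To see this, order a cycle so that $B_m$ lies in the most numerous class visited, say class $j$. There are at most $(L+1)N_j$ choices for $i_1$. Each of the first $m-1$ buckets contributes a $g$-bounded factor to the expectation. There are boundedly many choices of $i_m$ and $i_m'$, and these lie in one bucket with probability $O(n_g/N_j)$. We choose a partition with a $g$-bounded number of cycles and discard one bucket from each cycle.

Let $D_g$ be the model space whose coordinates are the remaining buckets, with their classes. It has about $m_j/\mu$ coordinates of class $j$. Define $J:Z_g\to D_g$ by $Je_i=e_B$ for $i\in B$.

Let $\cI$ be a set of at most $l$ buckets. Divide their coordinates into \emph{clusters}, the connected components for the neighbour relation. Form the bipartite multigraph whose vertices are the buckets and the clusters, and whose edges are the coordinates. It is a forest, since there are no cycles. Root each tree at a bucket. Call a coordinate \emph{far} if it joins a cluster to its parent. No two far coordinates are neighbours, and each bucket has at most one coordinate which is not far. On the coordinates of $\cI$, write
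\[
J=J'+J'',
\]
where $J'$ is the restriction to the far coordinates. Then $J''$ and its adjoint are contractions in both norms.

\begin{lemma}\label{le:far}
We have $\|a_gJ'^*\|+\|J'b_g\|+\|a_g\chi_{\mathrm{far}}\|\lesssim\sqrt\mu$.
\end{lemma}

\begin{proof}
The far coordinates have disjoint supports, which gives the Euclidean bounds.

Let $y\in D_g$. Approximate $a_gJ'^*y$ by keeping only the buckets of class at most $k-r-1$ in a best approximant $y_k$, and replacing each $a_ge_i$ by its best approximant in $\Sigma_k$. The result lies in $\Sigma_{k+1}$, so
\[
d_{k+1}(a_gJ'^*y)^2\lesssim\mu\, d_k(y)^2+\mu\sum_{\cl(B)\ge k-r}|y_B|^2+\sum_B|y_B|^2\sum_{i\in B}d_k(a_ge_i)^2 .
\]
Multiply by $2^k$ and sum, using \eqref{eq:basic} and $\|a_ge_i\|^2\lesssim2^{\cl(i)}\tau_{\cl(i)}$. This bounds $\|a_gJ'^*\|$. The same argument, with buckets of one element, bounds $\|a_g\chi_{\mathrm{far}}\|$.

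If $x_k\in\Sigma_k$, then $J'b_gx_k$ has at most $n_k$ nonzero entries. The rows of class $j$ have entries $O(\tau_j^{1/2})$, so the part of $J'b_gx_k$ in a class $j>k$ has squared length $O(n_k\tau_j|x_k|^2)$, which is tiny. Hence $d_k(J'b_gx)\lesssim\sqrt\mu\,d_k(x)$ up to a tiny error.
\end{proof}

Consider vectors whose support is small enough that the computations below involve at most $l$ buckets. On such vectors, in both norms,
\begin{equation}\label{eq:sparsebounds}
a_gJ^*\text{ and }Jb_g\text{ have norm }O(1+\sqrt\mu).
\end{equation}
On the coordinates of $\cI$ we have $J^*J-1=J'^*J'+J'^*J''+J''^*J'-\chi_{\mathrm{far}}$. So in case (i), on the same vectors,
\begin{equation}\label{eq:sparsei}
a_g(J^*J-1)b_g\text{ has norm }O(\sqrt\mu).
\end{equation}

In case (ii), let $\Delta$ be the diagonal operator on $D_g$ with $\Delta_B=\sum_{i\in B}(b_ga_g)_{ii}$. Use Corollary \ref{co:sparse} with $\Lambda$ the support of a best approximant of $ae_i$. For $i$ of class $j$ this gives
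\[
|(b_ga_g)_{ii}-(ba)_{ii}|\lesssim d_g(ae_i)|b^*e_i|+n_g^{-10}\lesssim2^{-C_0/2}\tau_j .
\]
If $C_0$ is large, it follows that $|\Delta_B|\approx\mu$. The operator $J'b_ga_gJ'^*$ is diagonal, and its entries are within $O(\tau_j)$ of those of $\Delta$. The other three terms in $Jb_ga_gJ^*$ have norm $O(\sqrt\mu)$. So on vectors of small support,
\begin{equation}\label{eq:sparseii}
Jb_ga_gJ^*-\Delta\text{ has norm }O(\sqrt\mu).
\end{equation}

\section{Completion of the Proof}

Let $T$ be one of the operators in \eqref{eq:sparsebounds}--\eqref{eq:sparseii}, and let $K$ be its bound on vectors of small support. Put
\[
\widehat T=T\,\mathbf 1_{[0,4K^2]}(T^*T).
\]
The matrix $T$ has $g$-bounded sparsity. If $x$ has $g$-bounded support, $m$ is $g$-bounded, and $l$ is large enough, then $\ip{(T^*T)^mx}{x}\le K^{2m}|x|^2$. Therefore $|(T-\widehat T)x|\le2K2^{-m}|x|$. We fix $l$ so that this error is at most $n_g^{-10}|x|$ for $x\in\Sigma_g$, and also for the images of such $x$ under the other operators in the list.

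Now $|\widehat T|\le2K$, and $\widehat T$ involves at most $n_{g+4}$ coordinates, of class at most $g$. Splitting $x$ into its best approximant in $\Sigma_g$ and the rest gives $\|\widehat T\|\lesssim K$. Let $a'$, $b'$ and $R$ be the direct sums over $g$ of the truncations of $a_gJ^*$, of $Jb_g$, and of the operator in \eqref{eq:sparsei} or \eqref{eq:sparseii}. Put $D=\bigoplus D_g$. Then $a'$ and $b'$ are morphisms, and $\|R\|\lesssim\sqrt\mu$.

In case (i), the $g$th summand of $a^\circ b^\circ-a'b'+R$ is bounded in the Euclidean norm and is tiny on $\Sigma_g$. Its value at $x$ therefore has length $O(d_g(x))$, up to a tiny error. By Lemma \ref{le:thin}(i) the sum is thin. Taking $\mu$ small proves (i).

In case (ii), the same argument shows that $b'a'-\Delta-R$ is thin. For large $\mu$, the morphism $\Delta+R$ is invertible. It remains to show that $(1-p)a'$ is thin; we then replace $b'$ by $(\Delta+R)^{-1}b'$. Since $(1-p)a_g=(1-p)(a_g-a)$, we have $2^g|(1-p)a_gu|^2\lesssim\|u\|^2$ by \eqref{eq:heavy}. Let $y\in D_g$ lie in $\Sigma_g$. The last estimate controls $(1-p)a_gJ''^*y$ directly. It also controls $(1-p)a_gJ'^*y$, because the vectors $(1-p)a_ge_i$ with $i$ far have mutual inner products at most $n_g^{-10}$. Thus $2^g|(1-p)a'y|^2\lesssim\|y\|^2$. The Euclidean bound extends this to all $y\in D_g$, and Lemma \ref{le:thin}(ii) applies. This completes the proof of Theorem \ref{th:compress}. \qed

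\chapter{Dilation of Subspaces}

Let $Y$ be a space. By Lemma \ref{le:basic}(iv) we may assume that $Y\subset\K^N$, with all classes $0$. Let $P$ be the orthogonal projection onto $Y$. Let $Y^\sharp$ be $\K^N$ with the squared norm $\|y\|^2+2^L|(1-P)y|^2$. It is the direct sum of $Y$ and a model space of class $L$.

We first compute, backwards in $k$, quadratic forms that measure the cost of moving a vector of $\Sigma_k$ into $Y$. These forms then determine a unitary dilation.

\section{Two Hardy Inequalities}

Fix a small absolute constant $\theta\le1/20$, and let $\kappa(s)=\min\{2s-2s^2,\theta\}$ on $[0,\theta]$. Let $\varepsilon>0$ be sufficiently small in terms of $L$.

Put $B_{L-1}=\theta(1-P)$. Given $0\le B_k\le\theta$, apply Lemma \ref{le:sparse} to $W=\theta-B_k$, and form $W_t$ for $t\le t^*=\lceil1/\varepsilon\rceil(T+1)$. Let $S_k$ be the set of nonzero rows of $W_{t^*}$, and put
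\[
g_k=\sum_{i\in S_k}W_{ii}.
\]
Since $W\ge0$, we have $W_{ii}\ge\tau_{t^*}^2$ on $S_k$. Thus $\#S_k$ is at most a $k$-bounded multiple of $g_k$. Also $|W_t|_2^2\le g_k$. The functions $\psi_t$ increase with $t$, so there are $T+1$ consecutive indices on which $|W_t-W_{t'}|_2^2\le\varepsilon g_k$. Let $t$ be uniformly distributed on the first $T$ of them. Let $\alpha_k$ be the random matrix obtained from $\theta-W_t$ by moving each eigenvalue to the nearest point of $[0,\theta]$. Define
\[
B_{k-1}=\E\,\kappa(\alpha_k)\qquad(k\ge0).
\]
The matrix $\alpha_k$ is $k$-local, and $\alpha_ke_i=\theta e_i$ for $i\notin S_k$.

Call a vector \emph{$k$-admissible} if it is the image of a vector in the unit ball of $\Sigma_k$ under a $(k-1)$-local operator. We choose the parameters in Lemma \ref{le:sparse} so that
\begin{equation}\label{eq:accurate}
\bigl|\E\ip{B_k\varphi(\alpha_k)w}{\varphi'(\alpha_k)w'}-\E\ip{\alpha_k\varphi(\alpha_k)w}{\varphi'(\alpha_k)w'}\bigr|\le1/n_k
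\end{equation}
for $k$-admissible $w,w'$ and for the finitely many functions $\varphi,\varphi'$ used below. This is possible because the two inner products are equal when $\alpha_k$ is replaced by $\Pi_tB_k\Pi_t$. The parameters are $k$-bounded and can be fixed before $Y$ is given.

Write
\[
\cE_k(w)=2^k\ip{B_kw}{w},\qquad H_k(w)=\E|\alpha_kw|^2 .
\]
Thus $\cE_{L-1}(w)\approx2^L|(1-P)w|^2$.

\begin{lemma}\label{le:hardy}
\begin{enumerate}
\item[(i)] If $y_k\in\Sigma_k$ and $|y_k|\le|y|$, then
\[
\sum_{k<L}2^kH_k(y_k)\lesssim|y|^2+\sum_{k<L}2^k|y-y_k|^2+2^L|(1-P)y|^2 .
\]
\item[(ii)] Let $c:[0,\theta]\to[0,1]$ be continuous, and suppose that
\[
h(s):=\kappa(s)/2-sc(s)^2\ge s^2/2 .
\]
For $k_0<k<L$, let $w_k$ be $k$-admissible and put $z_k=\E c(\alpha_k)w_k$. Then for any $z_{k_0}$,
\begin{multline*}
\cE_{L-1}(z_{L-1})+\frac12\sum_{k>k_0}2^k\,\E\ip{h(\alpha_k)w_k}{w_k}\\
\le\cE_{k_0}(z_{k_0})+4\sum_{k>k_0}2^k|w_k-z_{k-1}|^2+O(2^L/n_{k_0+1}).
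\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\kappa(s)/2\le s$, convexity of $\cE_{k-1}$ gives
\begin{equation}\label{eq:cross}
\cE_{k-1}(w)-\cE_{k-1}(z)\le2^{k+1}H_k(w)^{1/2}|w-z| .
\end{equation}

(i) Take $|y|=1$ and $y_{-1}=0$. By \eqref{eq:accurate} and the inequality $s\ge\kappa(s)/2+s^2$,
\[
\cE_k(y_k)\ge\cE_{k-1}(y_k)+2^kH_k(y_k)-2^k/n_k .
\]
Apply \eqref{eq:cross} with $w=y_{k-1}$ and $z=y_k$. We obtain
\[
\cE_k(y_k)-\cE_{k-1}(y_{k-1})\ge2^{k-1}H_k(y_k)-C2^k|y_k-y_{k-1}|^2-2^k/n_k .
\]
Now sum over $k$.

(ii) Put $h_k=\E\ip{h(\alpha_k)w_k}{w_k}$, so that $H_k(w_k)\le2h_k$. Convexity and \eqref{eq:accurate} give
\[
\cE_k(z_k)\le\cE_{k-1}(w_k)-2^kh_k+2^k/n_k .
\]
By \eqref{eq:cross}, $\cE_{k-1}(w_k)\le\cE_{k-1}(z_{k-1})+2^k(h_k/2+4|w_k-z_{k-1}|^2)$. Add these inequalities and sum.
\end{proof}

\section{The Dilation}

Let $f$ be the piecewise linear function equal to $1$ on $[0,\theta/4]$ and $0$ on $[\theta/3,\theta]$. For $1\le\lambda\le5$, the function $c(s)=f(s)(1-\lambda s)$ satisfies
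\begin{equation}\label{eq:diss}
h(s)\ge s^2/2+\theta(1-f(s)^2)/8 .
\end{equation}
Indeed, for $s\le\theta/3$ we have $h(s)\ge s^2-s^3+s(1-s)^2(1-f(s)^2)$, while for $s\ge\theta/3$ we have $h(s)\ge\theta/4$. Put
\[
F_k=\E f(\alpha_k),\qquad\beta_k=\E\,\alpha_kf(\alpha_k),\qquad G_k=F_k-5\beta_k,
\]
and $\widehat F_k=(1-F_k^2)^{1/2}$, $\widehat G_k=(1-G_k^2)^{1/2}$.

Take $2L+2$ copies of $\K^N$. Two of them have class $0$ and carry the \emph{state} $(z,v)$. For each $0\le k<L$, two more have class $k+1$ and carry variables $\phi_k,p_k$. Define unitaries, each fixing the variables not shown, by
\begin{align*}
\lambda_k(z,\phi_k)&=(F_kz+\widehat F_k\phi_k,\ \widehat F_kz-F_k\phi_k),\\
\omega_k(v,p_k)&=(G_kv+\widehat G_kp_k,\ \widehat G_kv-G_kp_k),\\
\rho_k(z,v)&=\bigl(\cos(2\beta_k)z+\sin(2\beta_k)v,\ \cos(2\beta_k)v-\sin(2\beta_k)z\bigr).
\end{align*}
Let
\[
\cU_k=(\rho_k\omega_k\lambda_k)\cdots(\rho_0\omega_0\lambda_0),\quad\Omega_k=\omega_k\cdots\omega_0,\quad U_k=\Omega_k^*\cU_k,\quad U=U_{L-1},
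\]
with $U_{-1}=1$. These operators are $k$-local.

In the domain of $U$, call the copies $\Phi_k$ and $\cP_k$ for $-1\le k<L$; here $\Phi_{-1}$ and $\cP_{-1}$ carry $z$ and $v$. In the range, give the copy carrying $z$ the norm of $Y^\sharp$, and call the copy carrying $\phi_k$ by the name $\Psi_k$. Let $\Phi$, $\Psi$, $\cP$ be the direct sums.

\begin{theorem}\label{th:dilation}
The unitary $U:\Phi\oplus\cP\to Y^\sharp\oplus\Psi\oplus\cP$ is an isomorphism. In particular, $Y$ is complemented in a model space.
\end{theorem}

\begin{proof}
Let $|x|=1$, and let $x_k\in\Sigma_k$ be best approximants, with $x_{-1}=0$. The variables $\phi_k,p_k$ of $x_k$ vanish. Let $w_k=(z,v)$ be the state of $\cU_{k-1}x_k$, and let $s_k$ be the state of $\cU_kx_k$. Then $w_k$ is $k$-admissible, $|w_k-s_{k-1}|\le|x_k-x_{k-1}|$, and
\[
s_k=\rho_k(F_kz,G_kv)=(F_kz+2\beta_kv,\ G_kv-2\beta_kz)+r_k,
\]
where $|r_k|\lesssim\theta(|\beta_kw_k|+|(1-F_k)w_k|)$ with a constant independent of $\theta$.

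For $\sigma=2$ and $\sigma=\frac12$ we have $2\sigma^2=5\sigma-2$. So the main term sends $z+\sigma v$ to
\[
(F_k-2\sigma\beta_k)(z+\sigma v)=\E\,f(\alpha_k)(1-2\sigma\alpha_k)(z+\sigma v).
\]
Apply Lemma \ref{le:hardy}(ii) to both combinations, and let $h_k$ be the sum of the two terms $\E\ip{h(\alpha_k)\,\cdot}{\cdot}$. By \eqref{eq:diss}, $|r_k|^2\le C\theta h_k$, with $C$ independent of $\theta$. If $\theta$ is small, the contributions of the $r_k$ are therefore absorbed by the left side of the lemma. This fixes $\theta$. Moreover,
\[
|(U_k-U_{k-1})x_k|\le|(\lambda_k-1)(z,0)|+|(\rho_k-1)(F_kz,G_kv)|\lesssim h_k^{1/2}.
\]
Writing $z_{L-1}$ for the first component of $s_{L-1}$, we conclude that for each $k_0\ge-1$,
\begin{multline}\label{eq:synthesis}
2^L|(1-P)z_{L-1}|^2+\sum_{k>k_0}2^k|(U_k-U_{k-1})x_k|^2\\
\lesssim\cE_{k_0}(s_{k_0})+\sum_{k>k_0}2^k|x_k-x_{k-1}|^2+2^L/n_{k_0+1}.
\end{multline}
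Here $\cE_{k_0}$ is summed over the two components. The vectors $U_kx_k$ lie in $\Sigma_{k+1}$ up to tiny errors. Taking $k_0=-1$ and using Lemma \ref{le:basic}(i), we get $\|Ux\|\lesssim\|x\|$.

Conversely, let $\xi$ be a unit vector in the range space, with best approximants $\xi_k$. Let $(y_k,v_k)$ be the state of $\Omega_{k-1}\xi_k$. Then $y_k$ is just the first component of $\xi_k$, and $|v_k-G_{k-1}v_{k-1}|\le|\xi_k-\xi_{k-1}|$ for $k\ge1$. The two parts of Lemma \ref{le:hardy} give
\[
\sum_k2^k\bigl(H_k(y_k)+H_k(v_k)\bigr)\lesssim\|\xi\|^2 .
\]
Since $1-f(s)\lesssim s^2$, we have
\[
|(U_k^*-U_{k-1}^*)\xi_k|^2\lesssim|(\rho_k^*-1)(y_k,G_kv_k)|^2+|(\lambda_k-1)(y_k,0)|^2\lesssim H_k(y_k)+H_k(v_k).
\]
Lemma \ref{le:basic}(i), applied to the vectors $U_k^*\xi_k$, gives $\|U^*\xi\|\lesssim\|\xi\|$.
\end{proof}

\section{Trace Estimates}

Let $\widetilde f$ be piecewise linear, equal to $1$ on $[0,0.6\theta]$ and $0$ on $[0.7\theta,\theta]$. Put $\widetilde F_k=\E\widetilde f(\alpha_k)$, $A_k=\E\alpha_k$ and $A_{-1}=\theta$. Define
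\[
\Theta_k=[\,\widetilde F_kA_k,\ \widetilde F_kA_{k-1}\,],\qquad\mu_k=|\Theta_k|_2^2,\qquad\delta=4^{-L}.
\]
Quantities $\mu_j$ and $g_j$ with $j$ outside $[0,L-1]$ are zero, and the corresponding sets $S_j$ are empty. The numbers $\mu_k$ and $\delta^2g_k$ will govern the sizes of all our model spaces.

In a statement about the index $k$, we write $o(g)$ for a quantity bounded by $\sum_{|j-k|\le2}g_j$ times a number that tends to $0$ with $\varepsilon$, uniformly in $Y$ and in the $n_j$. An operator is \emph{negligible} if its squared Hilbert--Schmidt norm is $o(g)$.

Lipschitz functions are Lipschitz for the Hilbert--Schmidt norm. So for a fixed Lipschitz $\varphi$, the matrices $\varphi(\alpha_k)$ for the different values of $t$, and their mean, agree up to negligible operators. Likewise $\widehat F_k-(1-f(\alpha_k)^2)^{1/2}$ is negligible. Here we use that $|F_k|_2^2\lesssim g_k$, and that $(1-x^2)^{1/2}$ can be approximated by Lipschitz functions with error at most $\xi|x|$ for any $\xi>0$. Note also that $\alpha_k$ has $O(g_k)$ eigenvalues below $0.9\theta$.

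\begin{lemma}\label{le:trace}
Let $\varphi$ be one of finitely many fixed continuous functions vanishing on $[0.9\theta,\theta]$. Let $X$ be a $(k-1)$-local contraction, and put $R=\varphi(\alpha_k)X$. Then
\[
\tr(R^*B_kR)\le\tr(R^*\alpha_kR)+o(g_k).
\]
\end{lemma}

\begin{proof}
On the range of $R$ the matrix $W_t$ is positive, and there $\theta-W_t\le\alpha_k$. So it suffices to show that $\tr(R^*(W-W_t)R)=o(g_k)$.

We have $|R|_2^2\lesssim g_k$. Approximate $\varphi(\alpha_k)$ by a polynomial in $W_t$ without constant term, and $X$ by a sparse matrix. This replaces $R$ by an $s$-sparse matrix $R'$ with $|R'|\lesssim1$ and $|R-R'|_2\le\varepsilon\tau_t\sqrt{g_k}$, and changes the trace by $o(g_k)$. The number $s$ does not depend on $\sigma_{t+1}$, so we may assume that $s\sigma_{t+1}\le\varepsilon$. The entries of $W-W_{t+1}$ are at most $\sigma_{t+1}$, so this matrix contributes $O(\varepsilon g_k)$. The contribution of $W_{t+1}-W_t$ is at most $|W_{t+1}-W_t|_2|R'R'^*|_2\lesssim\sqrt\varepsilon\,g_k$.
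\end{proof}

\begin{lemma}\label{le:onb}
Let $q$ be a $k$-local Hermitian contraction, supported on a set $S$ whose cardinality is at most a $k$-bounded multiple of $g_k+g_{k-1}$. Suppose that $|q|_2^2\lesssim g_k+g_{k-1}$ and that $q^2-q$ is negligible. Then there is a $k$-local contraction $u:\K^I\to\K^S$, with $\#I\le4|q|_2^2$, such that $u^*u-1$ and $uu^*-q$ are negligible.
\end{lemma}

\begin{proof}
Let $\bar q=\mathbf 1_{(1/2,\infty)}(q)$. Let $T$ be a continuous function of $q$, with values in $[0,1]$, equal to $0$ below $\frac12$ and $1$ above $\frac34$. Then $q-\bar q$ and $T-\bar q$ are negligible. Choose $0<\eta\le\varepsilon$, with $1/\eta$ $k$-bounded, such that $\eta\#S=o(g)$. For $I\subset S$, let $T_I$ consist of the corresponding columns of $T$. Choose $I$ to maximize $\eta^{-\#I}\det(T_I^*T_I)$, and let $\Pi\le\bar q$ project onto the range of $T_I$.

Adding a column does not increase the maximum. So each column of $T$ is within $\sqrt\eta$ of the range of $\Pi$, and hence $\bar q-\Pi$ is negligible. Removing a column does not increase it either. So the diagonal entries of $(T_I^*T_I)^{-1}$ are at most $1/\eta$, and at most $\eta\#I$ eigenvalues of $T_I^*T_I$ are below $\eta^2$. Take $u=T_I\varphi(T_I^*T_I)$ with $\varphi(s)=\min\{s^{-1/2},\eta^{-1}\}$.
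\end{proof}

\section{Reducing the Size of the Dilation}

\begin{theorem}\label{th:stable}
There are model spaces $Q$ and $D$ such that $Y\oplus Q\cong D$, and $D$ has sizes at most
\[
C\sum_{|j-k|\le r}\mu_j+C\delta^2\sum_{j\le k+r}g_j+n_{k+C}.
\]
\end{theorem}

\begin{proof}
The idea is that $U$ is close to a matching between $\Phi$ and $\Psi$, together with the identity on $\cP$. We first construct the matching. Class $L$ is thin, so no estimates are needed for $\Phi_{L-1}$ and $\cP_{L-1}$.

\step{Step 1: the matching.} Fix a value of $t$ at each level. Choose a subinterval of $[\theta/4,\theta/3]$, of length about $\varepsilon$, containing $O(\varepsilon g_k)$ eigenvalues of $\alpha_k$. Let $\Pi_k$ be the piecewise linear function of $\alpha_k$ which is $0$ to the left of this interval and $1$ to the right. Put $\Pi_{-1}=1$. Then $\Pi_k$ differs from a projection by a contraction of rank $o(g)$. Comparing functions of $\alpha_k$, we find that for $k\ge0$,
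\begin{equation}\label{eq:traces}
\begin{gathered}
|F_k-(1-\Pi_k)|_2^2+|\widehat F_k-\Pi_k|_2^2+|\beta_k|_2^2\lesssim\mu_k+o(g),\\
|(1-\Pi_k)\Pi_{k-1}|_2^2+|F_k\widehat F_{k-1}|_2^2\lesssim\mu_k+o(g),
\end{gathered}
\end{equation}
where $\widehat F_{-1}=1$.

Let $T_k=\Pi_{k+1}\Pi_k$. The operator $1-T_k^*T_k$ has rank $O(g_k+g_{k+1})$. Choose a subinterval of $[\frac14,\frac12]$, of length about $\varepsilon$, containing $o(g)$ eigenvalues of $T_k^*T_k$. Let $w_k=T_k\varphi(T_k^*T_k)$, where $\varphi(s)$ is $0$ to the left of this interval, $s^{-1/2}$ to the right, and linear on it. Up to negligible operators, $w_k$ is a partial isometry and
\[
q_k=\Pi_k-w_k^*w_k,\qquad q_{k+1}'=\Pi_{k+1}-w_kw_k^*
\]
are projections. For exact projections $\Pi_k$, the quantities $|q_k|_2^2$ and $|w_k-T_k|_2^2$ are $O(\tr(\Pi_k-T_k^*T_k))$. Perturbations of rank $o(g)$ do not affect this conclusion, so \eqref{eq:traces} gives
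\begin{equation}\label{eq:births}
|q_k|_2^2+|w_k-T_k|_2^2\lesssim\mu_{k+1}+o(g).
\end{equation}

Apply Lemma \ref{le:onb} to $q_k$ and $q'_{k+1}$. Give the domains of the resulting operators the classes of $\Phi_k$ and $\Psi_{k+1}$, and take direct sums over $k$. This gives model spaces $B$ and $\Gamma$, and morphisms $u:B\to\Phi$ and $u':\Gamma\to\Psi$. The space $B$ has at most $C\mu_{k+1}+o(g)$ coordinates of class $k+1$.

Let $S:\Phi\to\Psi$ have the blocks $-(1-\Pi_k):\Phi_k\to\Psi_k$ and $w_k:\Phi_k\to\Psi_{k+1}$. Define
\[
\widetilde S:\Gamma\oplus\Phi\to B\oplus\Psi,\qquad\widetilde S(\gamma,\phi)=(u^*\phi,\ S\phi+u'\gamma).
\]
Apart from class $L$, the blocks of $1-\widetilde S^*\widetilde S$ and $1-\widetilde S\widetilde S^*$ are local and negligible. They are supported in $B$, $\Gamma$ and the sets $S_j$ with nearby indices.

Let $\cN$ denote the operators that factor through a model space with sizes $o(g)+n_{k+C}$. Given a fixed $\eta>0$, each of these blocks $e$ is within $O(\eta)$ of $e\,\varphi(e^*e)$, where $\varphi$ is a continuous cutoff at $\eta^2$. Both factors are negligible. By Theorem \ref{th:compress}(i), $e$ is within $O(\eta)$ of $\cN$. In this application, as in Step 3, we may add $1/n_{k+r}$ to each weight in the support, at a total cost of $o(g)$. A Neumann series shows that $\widetilde S^*$ is invertible modulo $\cN$.

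\step{Step 2: $U$ is close to $S$.} Put $Z=\Phi\oplus\cP$, and extend $S$ by the identity on $\cP$. Let $e_i$ be a basis vector of $\Phi_k$ or $\cP_k$, with $-1\le k\le L-2$. If $i\notin S_k\cup S_{k+1}$, the definitions give $Ue_i=Se_i$ and $S^*Se_i=e_i$. We claim that
\begin{equation}\label{eq:columns}
\sum_{i\in S_k\cup S_{k+1}}\bigl(2^{-k}\|(U-S)e_i\|^2+|(U-S)e_i|^2\bigr)\lesssim\mu_k+\mu_{k+1}+o(g).
\end{equation}
Errors of size $2^{O(L)}/n_{k+2}$ in each term have sum $o(g)$, and we omit them. For $k=-1$, read $F_{-1}=\beta_{-1}=0$ and $\widehat G_{-1}=1$.

Suppose first that $e_i\in\Phi_k$. Then $U_{k+1}e_i$ is the sum of $-F_ke_i\in\Psi_k$, of $\widehat F_{k+1}\widehat F_ke_i\in\Psi_{k+1}$, and of a remainder $\xi$ with
\[
|\xi|\lesssim|\beta_k\widehat F_ke_i|+|F_{k+1}\widehat F_ke_i| .
\]
The operator $UU_{k+1}^*$ fixes the first two summands. The vector $U_{k+1}^*\xi$ lies, up to an omitted error, in $\Sigma_{k+3}$. So Theorem \ref{th:dilation} gives $\|UU_{k+1}^*\xi\|^2\lesssim2^k|\xi|^2$. The claim follows from \eqref{eq:traces} and \eqref{eq:births}.

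Now let $e_i\in\cP_k$. If the rotations $\rho_j$ were omitted, $U$ would fix $e_i$. Therefore both $U_{k+1}e_i-e_i$ and the difference between the state of $\cU_{k+1}e_i$ and $(0,G_{k+1}\widehat G_ke_i)$ have length
\[
O\bigl(|\beta_k\widehat G_ke_i|+|\beta_{k+1}G_{k+1}\widehat G_ke_i|\bigr).
\]
The sum of the squares of these lengths is $O(\mu_k+\mu_{k+1})+o(g)$. Apply \eqref{eq:synthesis} with $k_0=k+1$ and $x_j=e_i$ for $j\ge k+1$. It remains to bound
\[
\sum_i\ip{B_{k+1}G_{k+1}\widehat G_ke_i}{G_{k+1}\widehat G_ke_i}.
\]
By Lemma \ref{le:trace} and the inequality $\widehat G_k^2\lesssim A_k$, this is at most
\[
C\tr\bigl(A_k\alpha_{k+1}f(\alpha_{k+1})^2\bigr)+o(g)\lesssim\mu_{k+1}+o(g),
\]
by the Cauchy--Schwarz inequality. This proves \eqref{eq:columns}.

\step{Step 3: removing $Z$.} Compose $1_B\oplus U$ with $\widetilde S^*$. We obtain a morphism
\[
\widetilde U:B\oplus Z\to Y^\sharp\oplus\Gamma\oplus Z
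\]
which is invertible modulo $\cN$. Its block from $Z$ to $Z$ is $1+x$, where
\[
x=S^*(U-S)-(1-S^*S),\qquad x^*=U^*(S-U).
\]
Apply Theorem \ref{th:compress}(i) to $x^2$, restricting the middle space to the coordinates in \eqref{eq:columns} and those of class $L$. By \eqref{eq:births} and \eqref{eq:columns}, $x^2$ is within $\eta$ of an operator factoring through a model space $D_0$ whose sizes satisfy the bound in the theorem.

Multiply the component $Z$ of the range by the automorphism $e^{-x}$. The block becomes $e^{-x}(1+x)=1+\varphi(x)x^2$, with $\varphi$ entire. For small $\eta$ it therefore equals $d+a'b'$, where $d$ is an automorphism of $Z$, and $a':D_0\to Z$ and $b':Z\to D_0$ are morphisms. Write $u_{11},u_{12},u_{21}$ for the other blocks of the modified $\widetilde U$, and consider
\[
\begin{pmatrix}u_{11}&u_{12}&0\\u_{21}&d&a'\\0&-b'&1\end{pmatrix}:\ B\oplus Z\oplus D_0\to(Y^\sharp\oplus\Gamma)\oplus Z\oplus D_0 .
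\]
Its Schur complement with respect to the entry $1$ is the modified $\widetilde U$, so the matrix is invertible modulo $\cN$. Hence so is its Schur complement with respect to $d$, which maps $B\oplus D_0$ to $Y^\sharp\oplus\Gamma\oplus D_0$. Lemma \ref{le:lift} now gives
\[
Y^\sharp\oplus\Gamma\oplus D_0\oplus N'\cong B\oplus D_0\oplus N'' .
\]
The sizes of $N''$ satisfy the required bound when $\varepsilon$ is small enough in terms of $L$.
\end{proof}

\section{Complemented Model Spaces}

\begin{theorem}\label{th:summary}
There is an absolute integer $A$ with the following property. For every space $Y$ there are a space $Y'$, a thin space $H$, and model spaces $M,Q,D$ such that
\[
Y\oplus H\cong Y'\oplus M,\qquad Y\oplus Q\cong D,
\]
and $D$ is complemented in the sum $M^A$ of $A$ copies of $M$.
\end{theorem}

\begin{proof}
Let $c(s)=(\theta-\kappa(s))/(\theta-s)$, with $c(\theta)=0$. This function vanishes on $[0.6\theta,\theta]$, and $s\le1-c(s)\lesssim s$. It satisfies the hypothesis of Lemma \ref{le:hardy}(ii). Put $C_k=\E c(\alpha_k)$ and $E_k=C_{L-1}\cdots C_{k+1}$.

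Let $u$ be $(k+1)$-admissible. By Lemma \ref{le:hardy}(ii),
\begin{equation}\label{eq:ext}
\|PE_ku\|^2\lesssim2^k|u|^2+2^L/n_{k+1}.
\end{equation}
Since $(\theta-s)c(s)=\theta-\kappa(s)$, formula \eqref{eq:accurate} shows that $\ip{(\theta-B_j)C_jz}{u}$ is within $1/n_j$ of $\ip{(\theta-B_{j-1})z}{u}$ for $j$-admissible $z$ and $j>k$. Iterating, we get
\begin{equation}\label{eq:overlap}
\theta\ip{PE_ku}{u}=\ip{(\theta-B_k)u}{u}+O(1/n_{k+1}).
\end{equation}

\step{Step 1: a pair of morphisms.} Let $Z$ have one coordinate of class $k+1$ for each column of $\Theta_k$. Define
\[
V_kx=\sum_{j\le k}C_k\cdots C_{j+1}\Theta_jx^{(j)},\qquad V=PV_{L-1}:Z\to Y,
\]
where $x^{(j)}$ is the component of class $j+1$. We claim that $V$ and $V^*|_Y$ are morphisms.

Put $y^{(j)}=C_{j+1}\cdots C_ky$. Then $|y^{(j)}|^2-|y^{(j-1)}|^2\ge H_j(y^{(j)})$. The operators $A_j$, $1-\widetilde F_j$ and $1-C_j$ send a vector $w$ to vectors of length $O(H_j(w)^{1/2})$. Hence
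\[
|\Theta_j^*y^{(j)}|^2\lesssim H_j(y^{(j)})+H_{j-1}(y^{(j-1)}),
\]
where $H_{-1}(w)=|w|^2$. Summing over $j$ gives $|V_k|\lesssim1$.

For best approximants $x_k$ we have $V_kx_k=C_kV_{k-1}x_k$. So Lemma \ref{le:hardy}(ii) and Lemma \ref{le:basic}(i) show that $V$ is a morphism. For $y\in Y$ with best approximants $y_k$,
\[
|(V_k^*-V_{k-1}^*)y_k|^2\lesssim H_k(y_k)+H_{k-1}(y_{k-1})+|y_k-y_{k-1}|^2 .
\]
So Lemma \ref{le:hardy}(i) shows that $V^*|_Y$ is a morphism.

We enlarge $Z$ as follows. Let $1\le j\le k<L$ and $i\in S_{j-1}$, and let $t$ be one of the $T$ indices at level $j$. Add a coordinate of class $k+1$, and map it to $PE_ju$, where
\[
u=\delta\, T^{-1/2}\widetilde f(\alpha_j)e_i .
\]
The added operator has Euclidean norm at most $L\delta$. By \eqref{eq:basic}, $V$ and $V^*|_Y$ remain morphisms.

\step{Step 2: good coordinates.} Each coordinate of $Z$ is now mapped to a vector $PE_ju$. Call it \emph{good} if
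\[
\ip{(\theta-B_j)u}{u}\ge0.1\,\theta|u|^2\quad\text{and}\quad|u|^2\ge\xi_j .
\]
Here $1/\xi_j$ is a $j$-bounded number. The nonzero columns $u$ are indexed by $S_j\cup S_{j-1}$, so we can choose $\xi_j$ to make the total of $|u|^2$ lost through the second condition $o(g)$ for the columns of $\Theta_j$. For each added family we can make it at most $\varepsilon\delta^2g_{j-1}$.

By Lemma \ref{le:trace}, the columns of $\Theta_k$ satisfy
\[
\sum\ip{(\theta-B_k)u}{u}\ge0.3\,\theta\mu_k-o(g).
\]
So the good ones have $\sum|u|^2\gtrsim\mu_k-o(g)$. For an added family, $\theta-\kappa\le\theta\widetilde f^2$ gives $\sum|u|^2\ge\delta^2g_{j-1}$. By \eqref{eq:accurate},
\[
\sum\ip{(\theta-B_j)u}{u}\ge0.3\,\theta\sum|u|^2-\delta^2\#S_{j-1}/n_j .
\]
So the good ones have $\sum|u|^2\gtrsim\delta^2g_{j-1}$. Keep only the good coordinates. In class $k+1$, their total $m_{k+1}=\sum|u|^2$ satisfies
\begin{equation}\label{eq:mass}
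\mu_k\lesssim m_{k+1}+o(g),\qquad\delta^2\sum_{j<k}g_j\lesssim m_{k+1}.
\end{equation}

\step{Step 3: compression.} By Theorem \ref{th:dilation} there are a model space $E$ and morphisms $\iota:Y\to E$ and $\pi:E\to Y$ with $\pi\iota=1$. Put $a=\iota V$, $b=V^*\pi$ and $p=\iota\pi$. By \eqref{eq:ext} we may take the weights $t_i=C|u|^2$ in Theorem \ref{th:compress}. By \eqref{eq:overlap}, $(ba)_{ii}=|PE_ju|^2\gtrsim|u|^2$.

Part (ii) of that theorem gives a model space $M$, with sizes at least $m_k/C-n_{k+C}$, whose identity factors through $Y$ modulo a thin operator. Hence $M$ is complemented in $Y\oplus H$ for a thin $H$. We may add the same thin space to $M$ and to $H$. By \eqref{eq:mass}, the sizes of the space $D$ in Theorem \ref{th:stable} are then at most $C$ times the sum of the sizes of $M$ in the classes within $r$ of $k$. After changing its classes by at most $r$, the space $D$ is a coordinate subspace of $M^A$.
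\end{proof}

\chapter{From Dilations to Bases}

For a sequence of sizes $m=(m_j)$, write
\[
m[\gamma,\gamma']=\sum_{\gamma\le j\le\gamma'}m_j,\qquad F_m(\gamma)=\sum_{j\le\gamma}2^jm_j .
\]
These quantities control both complementation and absorption of model spaces.

\section{Comparison and Absorption}

\begin{lemma}\label{le:compare}
Let $Q$ and $M$ be model spaces, and let $T:Q\to M$ and $S:M\to Q$ satisfy $ST=1$ and $\|S\|,\|T\|\le K$. There are $r$ and $K'$, depending only on $K$, with the following property. After the classes of $Q$ are raised by $r$, up to a maximum of $L$, the sizes $q$ of $Q$ and $m$ of $M$ satisfy
\[
F_q(\gamma)\le K'F_m(\gamma),\qquad q[\gamma,\gamma']\le2m[\gamma,\gamma']+K'2^{-\gamma}F_m(\gamma-1).
\]
\end{lemma}

The coefficient $2$ does not depend on $K$, and this will be essential.

\begin{proof}
We work with the original classes. By \eqref{eq:basic}, a column of $S$ or $T$ of class $j$ satisfies $\sum2^{\cl(i)}|x_i|^2\le K^22^j$.

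Let $w$ be the diagonal operator on $Q$ with entries $2^{\cl(i)}$ in the classes at most $\gamma$, and $0$ elsewhere. Splitting $M$ after class $\gamma+r$ gives
\begin{align*}
F_q(\gamma)=\tr(wST)&\le|w^{1/2}S\chi_{\le\gamma+r}|_2\,|Tw^{1/2}|_2+K^22^{-r/2}F_q(\gamma)\\
&\le K^2F_m(\gamma+r)^{1/2}F_q(\gamma)^{1/2}+K^22^{-r/2}F_q(\gamma).
\end{align*}
For large $r$ this yields $F_q(\gamma)\le4K^4F_m(\gamma+r)$.

Let $\chi$ project onto the classes $[\gamma,\gamma']$ of $Q$. Write $\chi=\chi ST\chi$, and split $M$ into the classes below $\gamma$, those in $[\gamma,\gamma'+r]$, and the rest. The middle term has rank at most $m[\gamma,\gamma'+r]$. The other two have squared Hilbert--Schmidt norms at most $K^42^{-\gamma}F_m(\gamma-1)$ and $K^42^{-r}q[\gamma,\gamma']$. The squared Hilbert--Schmidt distance from $\chi$ to an operator of rank $n$ is at least $q[\gamma,\gamma']-n$. So for large $r$,
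\[
q[\gamma,\gamma']\le2m[\gamma,\gamma'+r]+4K^42^{-\gamma}F_m(\gamma-1).
\]
Now raise the classes of $Q$, and use $m[\gamma-r,\gamma-1]\le2^{r-\gamma}F_m(\gamma-1)$.
\end{proof}

\begin{lemma}\label{le:absorb}
Suppose that the sizes $q$ of $Q$ and $m$ of $M$ satisfy
\[
F_q(\gamma)\le KF_m(\gamma),\qquad q[\gamma,\gamma']\le\tfrac14m[\gamma,\gamma']+K2^{-\gamma}F_m(\gamma-1)
\]
for all $\gamma\le\gamma'$, where $K$ is an absolute integer. Then $M\oplus H\cong M'\oplus Q$ for some thin $H$ and some model space $M'$.
\end{lemma}

\begin{proof}
After adding a thin space, we can write $M=M_1\oplus M_2$, each summand having sizes $m/2$. Take the coordinates of $Q$ in order of increasing class. Match each with an unused coordinate of $M_1$, of the largest available class not exceeding its own. This is possible by the hypothesis with $\gamma=0$. A matched pair has \emph{type} $(i,j)$ if its classes are $i$ in $M_1$ and $j$ in $Q$. We must show that the matched coordinates of $M_1$ can be promoted from class $i$ to class $j$.

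Let $x_\gamma$ be the number of pairs with $i<\gamma\le j$. If $x_\gamma>0$, let $\gamma'$ be the largest $j$ among them. All coordinates of $M_1$ in the classes $[\gamma,\gamma']$ were then used by coordinates of $Q$ in these classes. Hence $x_\gamma\le K2^{-\gamma}F_m(\gamma-1)$. Summing a geometric series for each pair gives
\[
F_x(\gamma)\le2F_q(\gamma)+2^{\gamma+1}x_\gamma\le4KF_m(\gamma).
\]

Divide the pairs into $8K$ batches, as evenly as possible within each type. For one batch, let $X$ be the model space having, for each pair of type $(i,j)$, one coordinate in each of the classes $i+1,\dots,j$. The lists
\[
i,i+1,\dots,j\qquad\text{and}\qquad i+1,\dots,j,j
\]
differ by at most $1$ in each place. So in the presence of $X$, the whole batch can be promoted by an isomorphism. The same is true in the presence of any space containing $X$ as a complemented subspace, and that space is left unchanged. Since there are only $8K$ batches, it suffices to show that $X$ is complemented in $M_2\oplus H$ for a thin $H$.

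The sizes of $X$ are at most $x_t/8K+(L+1)^2$. Since $F_x/8K\le F_{m/2}$, a greedy choice gives numbers $a_{it}\ge0$, for $i\le t$, with
\[
\sum_ta_{it}\le m_i/2,\qquad\sum_i2^{i-t}a_{it}=x_t/8K .
\]
Let $t<L$ and $\rho=2^{i-t}$. For a sufficiently large $t$-bounded multiple $b_t$ of $2^L$, there is an orthogonal projection $R$ on $\K^{b_t}$ of rank $\rho b_t$ such that all entries of $R-\rho1$ have modulus at most $\rho/n_t$. A random projection has this property. Apply $R$ on each of $\lfloor a_{it}/b_t\rfloor$ disjoint blocks of coordinates of class $i$ in $M_2$. Choose orthonormal bases of the ranges block by block, and give their elements class $t$. Then
\[
|Ry|^2\lesssim\rho|y|^2+d_t(y)^2,\qquad\text{so}\qquad2^t|Ry|^2\lesssim\|y\|^2 .
\]
The coordinate map is $b_t$-sparse, so it is a morphism. Its adjoint is a morphism and is a right inverse for it. We obtain a complemented model space of class $t$ and dimension at least $2^{i-t}a_{it}-b_t$. Use disjoint blocks for the different pairs $(i,t)$. The missing coordinates, together with those of class $L$, form a thin space.
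\end{proof}

\section{The Basis Theorem}

\begin{theorem}\label{th:finite}
For every space $Y$ there is a thin space $H$ such that $Y\oplus H$ is isomorphic to a model space, with an absolute constant.
\end{theorem}

\begin{proof}
Let $T=8A^2$ and $Y_0=Y$. Apply Theorem \ref{th:summary} successively to obtain
\[
Y_t\oplus H_t\cong Y_{t+1}\oplus M_t,\qquad Y_t\oplus Q_t\cong D_t\qquad(0\le t\le T),
\]
with $D_t$ complemented in $M_t^A$. Put $H_*=\bigoplus_tH_t$.

Fix $t<T$. The space $Q_T$ is complemented in $M_T^A$. The space $M_T$ is complemented in $Y_t\oplus H_*$, and $Y_t$ is complemented in $M_t^A$. Hence $Q_T$ is complemented in $M_t^{A^2}\oplus H_*^A$. The constant is absolute, because $T$ is.

Apply Lemma \ref{le:compare} for each $t<T$, with a common $r$, and average the resulting inequalities. Since $2A^2/T=\frac14$, the hypotheses of Lemma \ref{le:absorb} hold for $Q=Q_T$, with its classes raised by $r$, and
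\[
M=M_0\oplus\dots\oplus M_{T-1}\oplus H_*^{8A}.
\]
Thus, for a suitable thin $H$,
\[
Y\oplus H\cong Y_T\oplus Q_T\oplus M'\cong D_T\oplus M' . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $E$ be the model space with $2n_{L-1}$ coordinates, all of class $0$. Its equivalent norm from Section 1.1 is $1$-symmetric. We have $\|e_i\|=1$ and $\|\sum\pm e_i\|^2\gtrsim2^L\dim E$, so the distance from $E$ to Euclidean space tends to infinity with $L$. Thin spaces are uniformly Hilbertian, and model spaces have uniformly unconditional bases. Theorem \ref{th:finite} completes the proof.
\end{proof}

\chapter{The Example}

We now form an $\ell_2$-sum of the spaces in Theorem B. Following Johnson \cite{J}, we arrange that each summand is almost Euclidean on subspaces whose dimension is comparable to that of the earlier summands.

\section{The Space}

Suppose that $E_1,\dots,E_{L-1}$ have been chosen. Let $d_L=1+\sum_{s<L}\dim E_s$, and choose $\eta_L>0$, smaller than its predecessors, so that $d_L\sqrt{\eta_L}$ is a sufficiently small multiple of $4^{-L}$. Take a large integer $T$ and a rapidly increasing sequence $\nu_0<\dots<\nu_{LT}$, such that $n_k=\nu_{kT}$ satisfies our standing assumptions. Let $E_L$ be the corresponding space from Theorem B.

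Write $\sigma_\nu(x)$ for the Euclidean distance from $x$ to the vectors with at most $\nu$ nonzero entries. Put $w_t=2^{(t+1)/T}-2^{t/T}$ and
\[
\varrho_L(x)^2=|x|^2+\sum_{t<LT}w_t\,\sigma_{\nu_t}(x)^2 .
\]
Grouping the terms in blocks of length $T$ shows that $\varrho_L(x)\approx\|x\|$.

\begin{lemma}\label{le:local}
The parameters can be chosen so that, on every subspace of $E_L$ of dimension at most $d_L$, there is a quadratic form $q$ with $q\le\varrho_L^2\le(1+\eta_L)q$.
\end{lemma}

\begin{proof}
Let $\xi>0$ be small. Let $S_t$ consist of the coordinates at which the orthogonal projection onto the subspace has diagonal entry at least $\xi/\nu_t$. Then $\#S_t\le d_L\nu_t/\xi\le\nu_{t+1}$, and on the subspace,
\[
\sigma_{\nu_{t+1}}(x)^2\le|(1-\chi_{S_t})x|^2\le\sigma_{\nu_t}(x)^2+\xi|x|^2 .
\]
The form $q_0(x)=|x|^2+\sum_tw_t|(1-\chi_{S_t})x|^2$ therefore satisfies
\[
(1+2^L\xi)^{-1}q_0\le\varrho_L^2\le2^{1/T}q_0 .
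\]
Take $\xi$ small and $T$ large.
\end{proof}

Let
\[
X=\Bigl(\sum_{L\ge1}E_L\Bigr)_{\ell_2}.
\]
This space is reflexive and is not isomorphic to a Hilbert space. Its norm is equivalent to $\varrho(x)=(\sum\varrho_L(x_L)^2)^{1/2}$. The conclusion of Lemma \ref{le:local}, with $d_{s+1}$ and $\eta_{s+1}$, holds for $\varrho$ on the tail $X_{>s}=(\sum_{L>s}E_L)_{\ell_2}$.

\section{Its Subspaces}

\begin{proof}[Proof of Theorem A]
Let $Y\subset X$ be closed and infinite-dimensional, and put $Y^s=Y\cap X_{>s-1}$. The quotient $Y^s/Y^{s+1}$ has dimension $d<d_{s+1}$. Choose an Auerbach basis of this quotient. Lift its elements to vectors $f_i=(v_i,u_i)\in E_s\oplus X_{>s}$ in $Y^s$, with $\varrho(u_i)^2$ within $\eta=\eta_{s+1}$ of its infimum over all lifts. Then $\varrho(f_i)\lesssim1$. Let $F_s$ be the span of the $f_i$. If $f=\sum a_if_i$, then $|a_i|\lesssim\varrho(f)$.

Let $y\in Y^{s+1}$. On the span of $u_1,\dots,u_d,y$, approximate $\varrho^2$ by a quadratic form $q$ as in Lemma \ref{le:local}. Near minimality gives $q(u_i+ty)\ge q(u_i)-C\eta$ for every scalar $t$. Hence $|q(u_i,y)|\lesssim\sqrt\eta\,\varrho(y)$. It follows that for $f\in F_s$,
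\begin{align*}
\bigl|\varrho(f+y)^2-\varrho(f)^2-\varrho(y)^2\bigr|&\le Cd\sqrt\eta\,\bigl(\varrho(f)^2+\varrho(y)^2\bigr)\\
&\le2^{-s-2}\bigl(\varrho(f)^2+\varrho(y)^2\bigr).
\end{align*}
We have $Y^s=F_s\oplus Y^{s+1}$ and $\bigcap_sY^s=\{0\}$. Iterating the estimate shows that $Y$ is isomorphic to $(\sum F_s)_{\ell_2}$, with an absolute constant.

The span of the $u_i$ is uniformly Hilbertian. So $F_s$ is uniformly isomorphic to a subspace of a model space with the parameters of $E_s$, namely the sum of $E_s$ and a space of class $s$. By Theorem \ref{th:finite} there is a finite-dimensional Hilbert space $H_s$ such that $F_s\oplus H_s$ has an unconditional basis with an absolute constant.

Infinitely many $F_s$ are nonzero, and choosing a unit vector in each gives a complemented copy of $\ell_2$ in $(\sum F_s)_{\ell_2}$. Therefore $Y$ is uniformly isomorphic to
\[
Y\oplus\Bigl(\sum_sH_s\Bigr)_{\ell_2},\qquad\text{and hence to}\qquad\Bigl(\sum_s(F_s\oplus H_s)\Bigr)_{\ell_2}.
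\]
The last space has an unconditional basis with an absolute constant.
\end{proof}

Our estimates allow errors that are small in terms of the number $L$ of classes, and so they do not apply directly to a single norm with infinitely many classes. This leaves the following question.

\bigskip
\noindent{\bf Problem A.} Can the space in Theorem A have a symmetric basis?

\backmatter

\end{document}
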